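\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\proofname}{\textnormal{\textsc{Proof}}}

\begin{document}

\title{CONTRACTIBLE 4-MANIFOLDS AND THE DISJOINT SPINES PROPERTY}
\author{Claude}
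\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 4-ball is the only compact contractible 4-manifold that contains two disjoint spines. Equivalently, no other compact contractible 4-manifold is the union of two open collars on its boundary. This answers a question of Guilbault, and it holds for topological manifolds and for wild spines. The proof combines a finite-dimensional parity count of flat connections with finite covers of the boundary whose first homology is carried by a sparse graph. By a separate argument we show that the Mazur manifold is not the union of two piecewise-linear 4-balls, which answers the piecewise-linear form of a question of Sparks.
\end{abstract}

\maketitle

\section{Introduction}

Gabai \cite{Gab11} covered the Whitehead manifold by two copies of $\RR^3$. Garity, Repov\v{s} and Wright \cite{GRW18} then found uncountably many contractible open 3-manifolds that can be covered in this way, and uncountably many that cannot. For a compact contractible manifold $X$ there are two standard pieces with which to try the same thing: a ball, and an open collar on $\partial X$. The complement of an open collar is called a \emph{spine}, so $X$ is the union of two open collars exactly when it contains two disjoint spines.

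Below dimension four, $X$ is a ball. Above dimension four, $X$ is always the union of two balls that meet in a ball (see \cite{AG95} and \cite[Section 2]{Spa16}), and in high dimensions Guilbault \cite{Gui95} constructed examples, other than balls, that contain disjoint spines. In dimension four, Sparks \cite{Spa16} extended earlier work of Glaser by finding infinitely many contractible manifolds that are unions of two balls meeting in a ball. The following questions were posed by Guilbault \cite{Gui19} and by Sparks \cite[Section 3.1]{Spa16}, respectively.
\begin{enumerate}
\item[1)] Does the Mazur manifold \cite{Maz61}, or any compact contractible 4-manifold other than the ball, contain two disjoint spines?
\item[2)] Is the Mazur manifold the union of two 4-balls that meet in a 4-ball?
\end{enumerate}
Our main result, Theorem \ref{Main}, settles the first question: \emph{a compact contractible 4-manifold with two disjoint spines is homeomorphic to the 4-ball.} Nothing is assumed about smoothness of the manifold or tameness of the spines. Theorem \ref{TwoBalls} gives a negative answer to the second question for piecewise-linear balls, and more generally for balls whose interiors in $X$ cover $X$. It applies to every contractible 4-manifold, other than the ball, whose boundary is irreducible and non-Haken.

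The idea for the first question is as follows. Removing neighborhoods of two disjoint spines leaves a 4-manifold of Euler characteristic $-1$. Each spine supplies a unitary representation of its fundamental group. The negative Euler characteristic forces the sum of these representations to deform, and a parity count then demands a second reducible representation, which does not exist. The difficulty is that representations of $\pi_1(\partial X)$ need not be rigid. We use the regular representation of a large finite quotient, and hold it in place with comparatively few equations, indexed by the edges of a sparse graph.

Several ideas are borrowed. Counting ends of a moduli space at reducible connections is due to Donaldson \cite{Don83} and to Fintushel and Stern \cite{FS85}; Mati\'c \cite{Mat88} and Ruberman \cite{Rub88} applied it to flat connections on smooth manifolds. Discarding the positive half of an isotropic system of equations is the device of Borisov and Joyce \cite{BJ17}. Chern--Weil integrals of almost flat discrete data go back to \cite{Lus82, CGM90}, and short cycles in deep covers were used by Fr\k{a}czyk \cite{Fra22}. The argument for the second question has the outline of \cite[Section 5]{GRW18}, and uses a degree argument in the manner of \cite{GR62} and \cite{Ago22}.

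\section{Definitions and Preliminaries}

Four-manifolds are topological unless we say otherwise. Dimensions of vector spaces are real dimensions. We write $h^k$ for $\dim H^k$, and $b_1(H)$ for the first Betti number of a group $H$.

\begin{definition}
A \emph{spine} of a compact manifold $X$ is a compact set $K\subset \Int X$ such that $X-K$ is homeomorphic to $\partial X\times[0,1)$. We say that $X$ has the \emph{disjoint spines property} if it contains two disjoint spines.
\end{definition}

\textbf{Note:} These sets are called pseudo-spines in \cite{AG96}. If $X$ is piecewise-linear and collapses to a polyhedron $K\subset\Int X$, then $K$ is a spine by regular neighborhood theory \cite{RS82}.

We use the following results. The first three rely on Perelman's geometrization theorem, for which see \cite{AFW15}.
\begin{itemize}
\item The boundary of a compact contractible 4-manifold is a homology 3-sphere. If the boundary is simply connected, the manifold is a ball \cite{FQ90}.
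\item Fundamental groups of closed 3-manifolds are residually finite. A homology 3-sphere other than $S^3$ has a prime summand that is either aspherical or has a nontrivial finite fundamental group \cite{AFW15}.
\item Let $P$ be a closed aspherical 3-manifold, and let $H_1\supset H_2\supset\cdots$ be normal subgroups of finite index in $\pi_1(P)$ with trivial intersection. Then $b_1(H_i)/[\pi_1(P):H_i]\to0$ \cite{LL95, Luc94}.
\item A finitely generated group of linear growth is virtually cyclic \cite{WD84}.
\item A compact manifold has the homotopy type of a finite complex \cite{KS69}.
\item A map of connected complexes that is a homology equivalence induces isomorphisms on all lower central quotients of the fundamental groups \cite{Sta65}.
\item In a semialgebraic triangulation of a compact real algebraic set of dimension $d$, the sum of the $d$-simplices is a cycle mod 2 \cite[Chapter 11]{BCR98}.
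\end{itemize}

An action of $S^1$ is \emph{semifree} if it is free off the fixed set. The next result is the standard count of ends, in the form we need.

\begin{theorem}[\textbf{Parity Theorem}]\label{Parity}
Let $S^1$ act smoothly and semifreely on a manifold $\cU$ without boundary. Let $\sigma$ be a smooth equivariant section of an equivariant vector bundle $V$ over $\cU$. Suppose that the zero set of $\sigma$ is compact and contains exactly one fixed point $p$. Write $T_p\cU=T^0\oplus T'$ and $V_p=V^0\oplus V'$, where $T^0$ and $V^0$ are the fixed subspaces and $T'$ and $V'$ are their invariant complements. If $S^1$ acts freely on $V'-\{0\}$ and the derivative of $\sigma$ takes $T^0$ isomorphically onto $V^0$, then $\dim T'\le\dim V'$.
\end{theorem}

\begin{proof}
Give $T'$ and $V'$ the complex structures in which $S^1$ acts by scalar multiplication, and suppose that $\dim T'>\dim V'$. Replace $\cU$ by the component containing $p$. By adding copies of $\cU\times\CC$ to $V$, and zero components to $\sigma$, we may assume that $\dim T'=\dim V'+2$. We make two equivariant perturbations with compact support, so the zero set stays compact.

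First work in an equivariant chart at $p$. Add to $\sigma$ a complex linear map $T'\to V'$ times an invariant bump function, so that the derivative at $p$ becomes surjective. This does not alter $\sigma$ on the fixed set. Near $p$ the zero set is now a disk that $S^1$ rotates about $p$. The action is free at all other zeros, so a second perturbation, supported in the free part, makes $\sigma$ transverse to zero. The zero set is then a closed surface. Its quotient by $S^1$ is a compact 1-manifold with exactly one boundary point, which is impossible.
\end{proof}

\section{Sparse Graphs in Finite Quotients}

Let $\pi$ be a group with a finite generating set $\Sigma$, and let $G=\pi/H$ be a finite quotient. The \emph{Cayley graph} has vertex set $G$, and an edge $(g,s)$ from $g$ to $sg$ for each $g\in G$ and $s\in\Sigma$. A path from $1$ to $g$ spells an element of $\pi$ that maps to $g$, each new letter being multiplied on the left. The loops at $1$ spell the elements of $H$. We write $|J|$ for the number of edges of a subgraph $J$.

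\begin{theorem}[\textbf{Sparse Graph Theorem}]\label{Sparse}
Let $M$ be a homology 3-sphere with an aspherical prime summand. Let $\Sigma$ be a finite generating set of $\pi=\pi_1(M)$, and let $\epsilon>0$. Then there are a finite quotient $G=\pi/H$ of order $n>1/\epsilon$ and a connected subgraph $J$ of its Cayley graph, containing $1$, such that:
\begin{enumerate}[\rm (a)]
\item $|J|\le\epsilon n$;
\item every element of $G$ is $g^{-1}g'$ for some vertices $g,g'$ of $J$;
\item the elements spelled by the loops of $J$ at $1$ span $H_1(H;\RR)$.
\end{enumerate}
In particular, $b_1(H)\le\epsilon n$.
\end{theorem}

\begin{proof}
Write $M=P\# M'$ with $P$ aspherical. Choose a descending chain of normal subgroups of finite index in $\pi_1(P)$ with trivial intersection, and let $H$ be the preimage in $\pi$ of a term far down the chain. The corresponding cover of $M$ is the sum of a cover of $P$ with copies of the homology sphere $M'$. Hence $b_1(H)/n\to0$ and $n\to\infty$ along the chain.

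The group $\pi_1(P)$ is not virtually cyclic. So there is an $r\ge1$ such that its ball of radius $r$, measured with the image of $\Sigma$, has at least $10r/\epsilon$ elements. Far down the chain the same is true in $G$. Choose a maximal subset of $G$ that contains $1$ and whose points are more than $2r$ apart. It has at most $\epsilon n/10r$ points, and every vertex is within $2r$ of one of them. These points can be linked to one another by paths of length at most $4r+1$. They therefore lie in a tree $T_0$ with at most $\epsilon n/2$ edges.

Extend $T_0$ to a maximal tree $T$ in which every vertex is joined to $T_0$ by a path of length at most $2r$. Each edge outside $T$ closes a loop, and these loops span $H_1(H;\RR)$. Select $b_1(H)$ such edges whose loops form a basis. Let $B$ be the set of vertices within $2r$ of $1$. Form $J$ from $T_0$, the selected edges, and the paths in $T$ that lead to $T_0$ from the points of $B$ and from the ends of the selected edges.

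Then (c) holds. Every element of $G$ is the product of an element of $B=B^{-1}$ and a vertex of $T_0$, which gives (b). Finally,
\[
|J|\le \epsilon n/2+(4r+1)\,b_1(H)+2r\,\#B .
\]
Since $r$ is fixed and $\#B$ is bounded, (a) holds far down the chain.
\end{proof}

\section{Flat Connections on Topological 4-Manifolds}\label{FlatSec}

\subsection{Connections and cochains}
Let $Z$ be a compact connected oriented 4-manifold with nonempty boundary $N$, and triangulate $N$. Using a simplicial mapping cylinder, choose a finite complex $Y\supset N$ that is homotopy equivalent to $Z$ relative to $N$. Order its vertices. Fix a real simplicial 4-chain $\zeta$, with $\partial\zeta$ in $N$, that represents the fundamental class.

\begin{definition}
A \emph{connection} $A$ assigns to each oriented edge $uv$ of $Y$ a matrix $A_{uv}\in U(m)$, with $A_{vu}=A_{uv}^{-1}$. We put $A_{uu}=1$. The \emph{holonomy} of an edge path $v_0\cdots v_k$ is $\hol(v_0\cdots v_k)=A_{v_0v_1}\cdots A_{v_{k-1}v_k}$. A \emph{gauge transformation} $g$ assigns an element of $U(m)$ to each vertex, and changes $A_{uv}$ to $g_uA_{uv}g_v^{-1}$. When the holonomy around every triangle is close to $1$, the \emph{curvature} $F$ is defined by
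\[
F(uvw)=\log(A_{uv}A_{vw}A_{wu}),\qquad u<v<w .
\]
The connection is \emph{flat} if $F=0$.
\end{definition}

The symbol $O(\cdot)$ denotes a bound whose constant does not depend on $A$. For instance, two fixed homotopic edge loops have holonomies that differ by $O(|F|)$.

A $k$-\emph{cochain} $y$ assigns an element of the Lie algebra $\fu(m)$ to each simplex $v_0<\dots<v_k$. A gauge transformation acts on that element by $\Ad g_{v_0}$. We use the inner product $\langle y,y'\rangle=-\tr(yy')$, summed over simplices. Set
\[
(d_Ay)(v_0\cdots v_{k+1})=\Ad(A_{v_0v_1})\,y(v_1\cdots v_{k+1})+\sum_{i\ge1}(-1)^iy(v_0\cdots\widehat{v_i}\cdots v_{k+1}).
\]
Let $C^k$ be the space of $k$-cochains that vanish on $N$. When $A$ is flat, $(C^*,d_A)$ computes the cohomology of $(Z,N)$ with coefficients in $\fu(m)$, twisted by the holonomy. For a 1-cochain $x$, let $e^xA$ be the connection with values $\exp(x(uv))A_{uv}$ for $u<v$. If $A$ is flat, the curvature of $e^xA$ is $d_Ax+O(|x|^2)$.

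We next represent the cup product by a symmetric form. Let $t_v$ be the barycentric coordinates of $Y$, and put $p_v=t_v^2/\sum_w t_w^2$. For a triangle $u<v<w$, the Whitney form is
\[
\omega_{uvw}=2(p_u\,dp_v\wedge dp_w-p_v\,dp_u\wedge dp_w+p_w\,dp_u\wedge dp_v).
\]
On a simplex with first vertex $v_0$, a 2-cochain $y$ gives the form $\omega(y)=\sum \Ad(A_{v_0u})\,y(uvw)\,\omega_{uvw}$, summed over the triangles of the simplex. Define
\[
Q_A(y,y')=\int_\zeta\langle\omega(y)\wedge\omega(y')\rangle .
\]
This form is symmetric, gauge invariant and smooth in $A$. For flat $A$, the simplicial de Rham theorem \cite{Dup78} shows that it induces the cup product pairing on $H^2(Z,N)$.

\subsection{A dimension count}
Let $A$ be flat, and let $L\subset\fu(m)$ be a subspace invariant under every $\Ad A_{uv}$. Use coefficients in $L$. Let $b^+$ and $b^-$ be the numbers of positive and negative eigenvalues of the cup product pairing on $H^2(Z,N)$, and define
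\[
n^\pm=\operatorname{rank}(d_A:C^2\to C^3)+b^\pm,\qquad
\ind^\pm=\dim C^1-\dim C^0-\dim C^2+n^\pm .
\]
Reversing the orientation of $Z$ interchanges the two signs.

\begin{lemma}\label{Count}
$\ind^++\ind^-=-\chi(Z)\dim L+h^0(N;L)-h^1(N;L)$.
\end{lemma}

\begin{proof}
Put $b_k=h^k(Z,N)$, so that $b_0=0$. Counting dimensions gives $\ind^\pm=b_1-b_2+b^\pm$. By duality, the radical of the pairing is the kernel of $H^2(Z,N)\to H^2(Z)$; let $\nu$ be its dimension. Since $\chi(N)=0$, we have $\chi(Z)\dim L=-b_1+b_2-b_3+b_4$. Therefore
\[
\ind^++\ind^-=2b_1-b_2-\nu=-\chi(Z)\dim L+b_1-b_3+b_4-\nu .
\]
Duality gives $b_3=h^1(Z)$ and $b_4=h^0(Z)$. The exact sequence of the pair gives
\[
h^0(Z)-h^0(N)+b_1-h^1(Z)+h^1(N)-\nu=0,
\]
and the formula follows.
\end{proof}

\subsection{Connections near the flat ones}
Fix a flat connection $A_0$ on $Y$. Let $\cR$ be the compact set of all flat connections that agree with $A_0$ on $N$. Distances between connections are measured in the bi-invariant product metric.

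\begin{theorem}[\textbf{Positive Bundle Theorem}]\label{Positive}
There are $\kappa,\eta>0$ such that, for every connection $A$ near $\cR$, the number $\eta$ is not an eigenvalue of the quadratic form
\[
q_A(y)=Q_A(y,y)+\kappa\,|d_Ay|^2\qquad\text{on } C^2 .
\]
The eigenspaces with eigenvalue greater than $\eta$ therefore add up to a smooth bundle $V^+$, which is compatible with gauge transformations. For $A\in\cR$ we have $\dim V_A^+=n^+$. If $\fu(m)$ is an orthogonal sum of subspaces invariant under every $\Ad A_{uv}$, the same equality holds in each summand.
\end{theorem}

\begin{proof}
Let $A\in\cR$. For every $\kappa$, the form $q_A$ is nonpositive on a space of cocycles that has codimension $n^+$ in $C^2$. Now take a maximal space of cocycles on which $Q_A$ is positive definite, and add to it a complement of the space of all cocycles. The sum has dimension $n^+$, and $q_A$ is positive definite on it for large $\kappa$. So $q_A$ never has more than $n^+$ positive eigenvalues, and it has exactly that many for all large $\kappa$.

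It follows that $n^+$ is lower semicontinuous on $\cR$. The same holds for $n^-$. By Lemma \ref{Count} their sum is constant, so both are locally constant. By compactness, a single $\kappa$ gives exactly $n^+$ positive eigenvalues at every point of $\cR$. These eigenvalues have a lower bound $2\eta>0$, and all the others are nonpositive. Hence $\eta$ is not an eigenvalue near $\cR$. For the last assertion, the upper bound $n^+$ holds in each summand, and the totals agree.
\end{proof}

The following estimate is proved in the Appendix.

\begin{theorem}[\textbf{Curvature Estimate}]\label{Curvature}
Let $A$ be a connection near $\cR$ whose restriction to $N$ is $e^xA_0$, where $x$ is a small 1-cocycle on $N$. Then
\[
F|_N=O(|x|^2),\qquad d_AF=O(|F|^2),\qquad Q_A(F,F)=O(|F|^3+|x|^3).
\]
\end{theorem}

\section{Only the Ball Has the Disjoint Spines Property}

\subsection{The complement of two spines}
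Throughout this section, $X$ is a compact contractible 4-manifold with disjoint spines $K_1$ and $K_2$. Put $M_0=\partial X$ and $\pi=\pi_1(M_0)$. For $j\in\{1,2\}$, we write $j'$ for the other index.

Let $X_j$ be the complement of $M_0\times[0,t)$ in $X$, in the collar $X-K_j$. For $t$ close to $1$, the sets $X_1$ and $X_2$ are disjoint. Each is a copy of $X$ with bicollared boundary $M_j$. Set
\[
Z=X-\Int X_1-\Int X_2,\qquad N=\partial Z=M_0\sqcup M_1\sqcup M_2 .
\]
Then $Z$ is connected and orientable, $\chi(Z)=-1$, and $Z\cup X_{j'}$ is a product cobordism from $M_0$ to $M_j$.

Choose $Y$ as in Section \ref{FlatSec}, and a maximal tree in $Y$ that meets each $M_i$ in a maximal tree. Choose vertices $z_i\in M_i$, and let $c_j$ be the path in the tree from $z_0$ to $z_j$. Inclusion induces a homomorphism
\[
\phi_j:\pi_1(Z,z_0)\longrightarrow\pi_1(Z\cup X_{j'})=\pi .
\]
Since $X_{j'}$ is simply connected, the kernel of $\phi_j$ is the normal closure of $\pi_1(M_{j'})$. We identify $\pi_1(M_j,z_j)$ with $\pi$ by means of $c_j$ and $\phi_j$. The three boundary components then give homomorphisms $\iota_0,\iota_1,\iota_2:\pi\to\pi_1(Z)$ with
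\[
\phi_j\iota_0=\phi_j\iota_j=\mathrm{id},\qquad \phi_j\iota_{j'}=1 .
\]

\subsection{The space of connections}
Let $\alpha_1$ and $\alpha_2$ be unitary representations of $\pi$ on $W_1=\CC^{m_1}$ and $W_2=\CC^{m_2}$. Put $\CC^m=W_1\oplus W_2$, and split
\[
\fu(m)=\fu(W_1)\oplus\fu(W_2)\oplus L,\qquad L\cong\Hom(W_2,W_1).
\]
Let $A_0$ be the flat connection that equals $1$ on the tree and has holonomy $\alpha_1\phi_1\oplus\alpha_2\phi_2$. On $M_j$ it acts by $\alpha_j$ on $W_j$ and trivially on $W_{j'}$. Define $\cR$ as in Section \ref{FlatSec}.

Let $\Lambda_j$ be the space of 1-cocycles on $M_j$, with values in $\fu(W_j)$, that are orthogonal to the coboundaries. Thus $\Lambda_j\cong H^1(\pi;\fu(W_j))$, with the action $\Ad\alpha_j$. Let $\cA$ be the manifold of connections that equal $A_0$ on $M_0$ and equal $e^{x_j}A_0$ on $M_j$, where $x=(x_1,x_2)$ lies in a small open ball about $0$ in $\Lambda_1\oplus\Lambda_2$. The set $\cR$ is the subset on which $F=0$ and $x=0$.

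Let $S_j$ be the algebra of block diagonal matrices whose $W_j$ block commutes with $\alpha_j$. For $t\in S^1$, let $\tau_t$ act by $1$ on $W_1$ and by $t$ on $W_2$. Let $\widehat\cG$ be the compact group of gauge transformations that are constant on each $M_i$, with value some $\tau_t$ on $M_0$ and value in $S_j$ on $M_j$. It preserves $\cA$ and $\cR$. The subgroup $\cG$ with $t=1$ acts freely, because $Y$ is connected. So $\cA/\cG$ is a manifold. The circle $\widehat\cG/\cG$ acts on it through the constant gauge transformations $\tau_t$, and these fix $A_0$.

\begin{definition}
A \emph{splitting} of $A\in\cA$ is an orthogonal decomposition $\CC^m=E_1\oplus E_2$ at each vertex such that:
\begin{enumerate}
\item every $A_{uv}$ takes the decomposition at $v$ to the decomposition at $u$;
\item $E_1=W_1$ and $E_2=W_2$ on $M_0$;
\item on $M_j$ the projection onto $E_1$ is constant and lies in $S_j$.
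\end{enumerate}
\end{definition}

\begin{lemma}\label{Semifree}
The circle acts semifreely on $\cA/\cG$, and every fixed connection has a splitting.
\end{lemma}

\begin{proof}
Suppose that $\tau_t$ fixes the class of $A$, where $t\ne1$. Then $A$ is fixed by an element of $\widehat\cG$ that equals $\tau_t$ on $M_0$. The eigenspaces of that element form a splitting. For any $t'\in S^1$, acting by $1$ on $E_1$ and by $t'$ on $E_2$ defines an element of $\widehat\cG$ that fixes $A$. So the whole circle fixes the class of $A$.
\end{proof}

\begin{definition}
A system of \emph{test equations} is a smooth $\widehat\cG$-equivariant map $\xi$ from $\cA$ to a finite-dimensional representation $\Xi$ of $\widehat\cG$, such that the constant transformations $\tau_t$ act freely on $\Xi-\{0\}$ and the following conditions hold.
\begin{enumerate}
\item[(T1)] If $A$ is near $\cR$ and $\xi(A)=0$, then $x=O(|F|)$.
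\item[(T2)] If $A\in\cR$ and $\xi(A)=0$, then every splitting of $A$ has $E_j=W_j$ at $z_j$, for $j=1,2$.
\end{enumerate}
\end{definition}

The next theorem says that a system of test equations must be large. We will then construct systems that are too small.

\begin{theorem}[\textbf{Lower Bound for Test Equations}]\label{Bound}
Every system of test equations satisfies
\[
\dim\Xi\ \ge\ m_1m_2-\tfrac12h^1(N;L),
\]
where $L$ is twisted by $A_0$.
\end{theorem}

\begin{proof}
We have $\dim L=2m_1m_2$ and $\chi(Z)=-1$. By Lemma \ref{Count}, we can orient $Z$ so that, at $A_0$ and with coefficients in $L$,
\begin{equation}\label{IndexEq}
\ind^+\ge m_1m_2-\tfrac12h^1(N;L).
\end{equation}
Let $\cU$ be the quotient by $\cG$ of a small open metric neighborhood of $\cR$ in $\cA$. Let $F'\in C^2$ be obtained from $F$ by setting its values on $N$ equal to zero. The bundle $V=(C^2/V^+)\oplus\Xi$ descends to $\cU$, and it has the $S^1$-equivariant section
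\[
\sigma(A)=\bigl(F'\bmod V_A^+,\ \xi(A)\bigr).
\]
We check the hypotheses of the Parity Theorem.

\emph{The zero set is compact.} Suppose that $\sigma(A)=0$. By (T1) and Theorem \ref{Curvature}, $F-F'=O(|F|^2)$. Hence $d_AF'=O(|F|^2)$ and $Q_A(F',F')=O(|F|^3)$. Since $F'\in V_A^+$,
\[
\eta|F'|^2\le q_A(F')=O(|F|^3).
\]
If the neighborhood is small enough, this forces $F=0$, and then $x=0$. So the zero set is the compact set $\{A\in\cR:\xi(A)=0\}/\cG$.

\emph{There is exactly one fixed zero.} Equivariance gives $\xi(A_0)=0$, so $A_0$ is a fixed zero. Let $A$ be any fixed zero, and take a splitting of $A$. By (T2), the splitting is $W_1\oplus W_2$ at both $z_1$ and $z_2$. The holonomy on $E_j$ is therefore trivial on $M_{j'}$, so it factors through $\phi_j$. It is $\alpha_j$ on $M_0$, so it equals $\alpha_j\phi_j$. Thus $A$ and $A_0$ have the same holonomy at $z_0$.

It follows that a gauge transformation $g$ with $g_{z_0}=1$ takes $A$ to $A_0$. The two connections agree on $N$. So $g$ is constant on each $M_i$, and its value there commutes with the holonomy of $M_i$. Since $g$ takes $E_j$ to $W_j$, its values on $M_1$ and $M_2$ are block diagonal. Hence $g\in\cG$.

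\emph{The derivative is an isomorphism on the fixed subspaces.} At $A_0$, the fixed subspaces are those with coefficients in $\fu(W_1)\oplus\fu(W_2)$. Use coefficients in $\fu(W_j)$, and write $d=d_{A_0}$. This coefficient system extends over the product $Z\cup X_{j'}$ and is trivial on $X_{j'}$. So
\begin{equation}\label{Vanish}
H^k(Z,M_0)\cong H^{k+1}(X_{j'},M_{j'})=0\qquad\text{for } k=1,2 .
\end{equation}
The corresponding part of $T^0$ is $(C^1\oplus\Lambda_j)/d(\mathfrak g)$. Here elements of $\Lambda_j$ are extended by zero, and $\mathfrak g$ consists of the 0-cochains that vanish on $M_0$ and are closed on $M_1\sqcup M_2$. The derivative of $F'$ is $d$. We claim that $d$ takes this quotient isomorphically onto the space of cocycles in $C^2$.

By \eqref{Vanish}, a cocycle in $C^2$ is $dy$ for some $y$ that vanishes on $M_0$. The restriction of $y$ to $M_1\sqcup M_2$ is closed. The space $\Lambda_j$ represents $H^1(M_j)$, and $H^1(M_{j'})=0$ because the coefficients are trivial there. So after changing $y$ by a coboundary we have $y\in C^1\oplus\Lambda_j$. This proves surjectivity. If $y\in C^1\oplus\Lambda_j$ is closed, then \eqref{Vanish} gives $y=df$ with $f=0$ on $M_0$. Since $\Lambda_j$ contains no nonzero coboundary, $f\in\mathfrak g$. This proves the claim.

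The map $H^2(Z,N)\to H^2(Z)$ factors through $H^2(Z,M_0)=0$. So $Q_{A_0}$, and with it $q_{A_0}$, vanishes on the cocycles in $C^2$, and $b^+=0$. By Theorem \ref{Positive}, $V^+$ is then a complement to the cocycles. Hence the derivative of $\sigma$ takes $T^0$ isomorphically onto $V^0$.

\emph{Conclusion.} With coefficients in $L$, we have $T'=C^1/dC^0$ and $V'=(C^2/V^+)\oplus\Xi$, and the circle acts freely on $V'-\{0\}$. By Theorem \ref{Positive},
\[
\dim T'-\dim V'=\ind^+-\dim\Xi .
\]
The action on $\cU$ is semifree by Lemma \ref{Semifree}. The Parity Theorem gives $\ind^+\le\dim\Xi$, and \eqref{IndexEq} completes the proof.
\end{proof}

\subsection{Summands with finite fundamental group}

\begin{lemma}\label{FiniteCase}
No prime summand of $M_0$ has a nontrivial finite fundamental group.
\end{lemma}

\begin{proof}
Suppose that $G$ is such a group. It is perfect, so it has at least three conjugacy classes. Hence it has two nonisomorphic nontrivial irreducible unitary representations. Let $\alpha_1$ and $\alpha_2$ be their pullbacks to $\pi$. The cover of $M_0$ with group $G$ is a homology sphere, so $H^1(\pi;\,\cdot\,)$ vanishes on every real representation that factors through $G$. Thus $\Lambda_1=\Lambda_2=0$ and $h^1(N;L)=0$.

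We show that $\Xi=0$ is a system of test equations, which contradicts Theorem \ref{Bound}. Condition (T1) is trivial. For (T2), take a splitting of $A\in\cR$. By Schur's Lemma, at $z_j$ the space $W_j$ lies in $E_1$ or in $E_2$. Suppose that it lies in $E_{j'}$. Then $E_j\subset W_{j'}$ at $z_j$, so the holonomy on $E_j$ is trivial on $M_j$. This holonomy is $\alpha_j$ on $M_0$, so it equals $\alpha_j\phi_{j'}$, and it is $\alpha_j$ on $M_{j'}$ as well. But the holonomy of $A$ on $M_{j'}$ is the sum of $\alpha_{j'}$ and a trivial representation, and does not contain $\alpha_j$. Therefore $W_j\subset E_j$ at $z_j$, and the dimensions agree.
\end{proof}

\subsection{Aspherical summands}
Suppose now that $M_0$ has an aspherical prime summand. Fix a finite generating set $\Sigma$ of $\pi$. For $s\in\Sigma$ and $j\in\{1,2\}$, the element $\iota_0(s)^{-1}\iota_j(s)$ lies in the kernel of $\phi_j$. So we can write
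\begin{equation}\label{Relation}
\iota_j(s)=\iota_0(s)\prod_{k=1}^{\ell}a_{jsk}\,y_{jsk}\,a_{jsk}^{-1},
\end{equation}
where $a_{jsk}$ is an edge path from $z_0$ to $z_{j'}$ and $y_{jsk}$ is an edge loop in $M_{j'}$. By allowing constant loops, we use the same $\ell$ for all $j$ and $s$. It is important that $\ell$ is chosen before any representation.

Given $\epsilon>0$, take $G=\pi/H$, $n$ and $J$ from Theorem \ref{Sparse}. Let both $\alpha_1$ and $\alpha_2$ be the regular representation $\alpha$ of $G$. So $W_j$ has an orthonormal basis $\{\delta^j_g: g\in G\}$ with $\alpha(g')\delta^j_g=\delta^j_{g'g}$. For $j=1,2$, impose the conditions
\begin{subequations}\label{Tests}
\begin{align}
\hol(a_{jsk})^{-1}\delta^j_g&\in W_j\quad\text{for each edge $(g,s)$ of $J$ and each $k$},\label{TestA}\\
\hol(c_j)^{-1}\delta^j_1&\in W_j .\label{TestB}
\end{align}
\end{subequations}
Let $\xi(A)$ be the list of the $W_{j'}$ components of all these vectors. It takes values in a sum $\Xi$ of copies of $W_1$ and $W_2$, with
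\begin{equation}\label{XiDim}
\dim\Xi=4n(\ell|J|+1).
\end{equation}
Gauge transformations in $\widehat\cG$ are block diagonal at $z_0$, $z_1$ and $z_2$, and act on each block by a scalar at $z_0$. So $\xi$ is equivariant for a linear action on $\Xi$. The transformation $\tau_t$ multiplies the components with $j=1$ by $t$, and those with $j=2$ by $t^{-1}$.

\begin{lemma}\label{TestLemma}
The map $\xi$ is a system of test equations.
\end{lemma}

\begin{proof}
Let $A$ be near $\cR$ with $\xi(A)=0$. Fix $j$ and write $\delta_g$ for $\delta_g^j$. The holonomy of $A$ on $M_{j'}$ is exactly trivial on $W_j$, since $x_{j'}$ takes values in $\fu(W_{j'})$. By \eqref{TestA}, if $(g,s)$ is an edge of $J$, the holonomy of each factor of the product in \eqref{Relation} fixes $\delta_g$. Hence
\[
\hol(\iota_j(s))\,\delta_g=\delta_{sg}+O(|F|).
\]
Put $w=\hol(c_j)^{-1}\delta_1$. By \eqref{TestB}, this is a unit vector in $W_j$. Take a fixed path in $J$ from $1$ to $g$, and regard the element $\gamma$ that it spells as a loop in $M_j$ at $z_j$. Applying the last equation one edge at a time gives
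\begin{equation}\label{Transport}
\hol(\gamma)\,w=\hol(c_j)^{-1}\delta_g+O(|F|).
\end{equation}
On $W_j$ we have $\hol(\gamma)=\alpha(g)+O(|x|)$. So the vectors $\alpha(g)w$, for $g$ a vertex of $J$, are orthonormal up to an error $O(|F|+|x|)$. The inner product of $\alpha(g)w$ with $\alpha(g')w$ depends only on $g^{-1}g'$. By Theorem \ref{Sparse}(b), we conclude that
\begin{equation}\label{Basis}
\{\alpha(g)w:g\in G\}\ \text{ is an orthonormal basis of $W_j$, up to an error } O(|F|+|x|).
\end{equation}

\emph{Proof of} (T1). Regard $x_j$ as a cocycle on the group $\pi$. Its restriction to $H$ is a homomorphism to $\fu(W_j)$, so it factors through $H_1(H;\RR)$. For fixed $h\in H$ and $\gamma\in\pi$ we have, on $W_j$,
\[
\hol(h)=1+x_j(h)+O(|x|^2),\qquad x_j(h)\,\alpha(\gamma)=\alpha(\gamma)\,x_j(\gamma^{-1}h\gamma).
\]
If $h$ is spelled by a loop of $J$, then \eqref{Transport} with $g=1$ gives
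\[
x_j(h)\,w=O(|F|+|x|^2).
\]
By Theorem \ref{Sparse}(c), the same estimate holds for each fixed $h\in H$. Apply it to $\gamma^{-1}h\gamma$, as $\gamma$ runs over coset representatives of $H$. We find that $x_j(h)\alpha(g)w=O(|F|+|x|^2)$ for all $g\in G$. By \eqref{Basis}, $x_j(h)=O(|F|+|x|^2)$.

Restriction to the finite index subgroup $H$ is injective on $H^1(\pi;\fu(W_j))\cong\Lambda_j$, and $H$ is finitely generated. Therefore $x_j=O(|F|+|x|^2)$. This holds for both values of $j$, and $x$ is small, so $x=O(|F|)$.

\emph{Proof of} (T2). Suppose that $A\in\cR$ has a splitting. The vector $\delta_1$ lies in $E_j$ at $z_0$, so $w$ lies in $E_j$ at $z_j$. That space is invariant under the holonomy of $M_j$. By \eqref{Basis} it contains $W_j$, and the dimensions agree.
\end{proof}

\subsection{Main Result on Spines}

\begin{theorem}\label{Main}
A compact contractible 4-manifold with the disjoint spines property is homeomorphic to the 4-ball.
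\end{theorem}

\begin{proof}
Suppose that $X$ has disjoint spines and is not a ball. Then $\pi\neq1$, so by Lemma \ref{FiniteCase} its boundary has an aspherical prime summand. Use the test equations \eqref{Tests}.

On each of the three components of $N$, the coefficient system $L$ is a sum of $n$ copies of the regular representation of $G$. Since $H^1(\pi;\CC[G])=H^1(H;\CC)$, we obtain $h^1(N;L)=6n\,b_1(H)$. Theorem \ref{Bound} and \eqref{XiDim} now give
\[
4n(\ell|J|+1)\ \ge\ n^2-3n\,b_1(H).
\]
Each of $|J|$, $b_1(H)$ and $1$ is at most $\epsilon n$. Hence $(4\ell+7)\epsilon\ge1$. This is a contradiction, because $\ell$ is fixed and $\epsilon$ is arbitrary.
\end{proof}

\begin{corollary}
Let $X$ be a compact contractible 4-manifold other than the ball. Then $X$ is not the union of two open collars on its boundary, and no homeomorphism of $X$ moves a spine off itself. In particular, the interior of the Mazur manifold contains an arc that meets its image under every homeomorphism of the manifold.
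\end{corollary}

\begin{proof}
The complement of an open collar is a spine, and so is the image of a spine under a homeomorphism. The Mazur manifold has a spine that is an arc \cite{AG96}.
\end{proof}

\textbf{Note:} Contractible cannot be weakened to acyclic in Theorem \ref{Main}. Let $P$ be a homology 3-sphere with an open ball removed. Then $P\times[0,1]$ is acyclic, and copies of a spine of $P$ at two different levels are disjoint spines.

\section{The Mazur Manifold Is Not the Union of Two Balls}

This section is independent of Sections 3--5. A \emph{Heegaard handlebody} in a closed 3-manifold is one side of a Heegaard splitting. We show that a cover by two balls would place such a handlebody inside one ball, and that no ball can contain one.

\begin{lemma}\label{NonHaken}
Let $M$ be a closed orientable irreducible 3-manifold that is not Haken. If $M$ is the union of two open sets $U_1$ and $U_2$, then one of them contains a Heegaard handlebody.
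\end{lemma}

\begin{proof}
Write $M=P_1\cup P_2$, where $P_i\subset U_i$ are compact submanifolds that meet in their common boundary $S$. If some component of $S$ is not a sphere, that component is compressible. An innermost disk argument then gives a disk that meets $S$ exactly in its boundary, which is essential in $S$. Transfer a thin neighborhood of this disk from the side containing it to the other side. This lowers the sum of the squares of the genera of the components of $S$. When all components are spheres, transfer an innermost ball. After finitely many steps $S$ is empty, and one side is all of $M$.

At each step one side shrinks and the other gains a 2-handle or a 3-handle. By general position, a graph can be pushed off such a handle. So any graph that can be isotoped into the new $P_i$ can be isotoped into the old $P_i$. It follows that the core graph of a Heegaard handlebody can be isotoped into $U_1$ or into $U_2$. A thin neighborhood of the graph is the required handlebody.
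\end{proof}

\begin{lemma}\label{NoHandlebody}
Let $X$ be a compact contractible 4-manifold with boundary $M$, and let $B\subset X$ be a 4-ball. If the interior of $B$ as a subset of $X$ contains a Heegaard handlebody $H$ of $M$, then $M$ is simply connected.
\end{lemma}

\begin{proof}
Let $H'$ be the complementary handlebody, let $g$ be its genus, and put $S=\partial H$. By invariance of domain, a neighborhood of $H$ in $M$ is an open subset of $\partial B=S^3$. Let $P$ be the closure of $\partial B-H$.

Regard $B$ as the unit ball. Let $B'$ be the union of the ball of radius $1/2$ with the radial product $H\times[1/2,1]$, and let $C$ be the closure of $X-B'$. Then $C$ is a manifold whose boundary consists of $H'$, the product $S\times[1/2,1]$, and a copy of $P$. Since $B'$ and $X$ are contractible, excision gives $H_*(C,P)=0$. Duality then gives $H_*(C,H')=0$. By Stallings' theorem, every element $\mu$ of the kernel of $\pi_1(S)\to\pi_1(H')$ maps into every term of the lower central series of $\pi_1(P)$.

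Fix $n$, and consider the compact real algebraic set $R=\Hom(\pi_1(P),U(n))$. The manifold $P$ has the homotopy type of a 2-complex, with $H_1(P)=\mathbb Z^g$ and $H_2(P)=0$. So the relators of the associated presentation have linearly independent exponent sums. By the implicit function theorem, the trivial representation $\mathbf 1$ has a connected semialgebraic neighborhood in $R$ that is an analytic manifold of dimension $gn^2$. Its tangent space at $\mathbf 1$ is $H^1(P;\fu(n))$. Let $R_0\subset R$ be the Zariski closure of this neighborhood. It has the same dimension and agrees with $R$ near $\mathbf 1$.

For $\mu$ as above, the function $\rho\mapsto\rho(\mu)-1$ vanishes to infinite order at $\mathbf 1$. So it vanishes on the neighborhood, and hence on $R_0$. Restriction to $\pi_1(S)$ therefore defines a map
\[
f:R_0\longrightarrow\Hom(\pi_1(H'),U(n))=U(n)^g .
\]
Its derivative at $\mathbf 1$ is the isomorphism $H^1(P;\fu(n))\cong H^1(C;\fu(n))\cong H^1(H';\fu(n))$. A representation of $\pi_1(P)$ that is trivial on $S$ extends over $P\cup H=S^3$, and so is trivial. Thus $\mathbf 1$ is the only preimage of the trivial representation. It follows that $f$ takes the mod 2 fundamental class of $R_0$ to that of $U(n)^g$. So $f$ is onto.

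Now let $\alpha:\pi_1(M)\to U(n)$ be any representation, and choose $\rho\in R_0$ with $f(\rho)=\alpha|_{H'}$. Then $\rho$ and $\alpha|_H$ agree on $S$, so they define a representation of $\pi_1(S^3)$. Hence $\alpha|_H$ is trivial. Since $\pi_1(H)$ maps onto $\pi_1(M)$, the representation $\alpha$ is trivial. As $n$ is arbitrary, residual finiteness gives $\pi_1(M)=1$.
\end{proof}

\begin{theorem}\label{TwoBalls}
Let $X$ be a compact contractible 4-manifold whose boundary is irreducible and not Haken. If $X$ is covered by the interiors in $X$ of two 4-balls, then $X$ is a 4-ball.
\end{theorem}

\begin{proof}
By Lemma \ref{NonHaken}, one of the two interiors contains a Heegaard handlebody of $\partial X$. By Lemma \ref{NoHandlebody}, $\partial X$ is simply connected.
\end{proof}

\begin{corollary}
The Mazur manifold is not the union of two piecewise-linear 4-balls, whatever their intersection.
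\end{corollary}

\begin{proof}
Regular neighborhoods of two such balls would be balls whose interiors cover the manifold \cite{RS82}. The boundary of the Mazur manifold is the Brieskorn sphere $\Sigma(2,5,7)$ \cite{AK79}. It is not simply connected, and it is irreducible and not Haken \cite[Chapter VI]{Jac80}.
\end{proof}

\section{Questions}

Coverings by two collars are now understood for all compact contractible 4-manifolds. Coverings by two balls are not. The examples of \cite{Spa16} show that some condition on the boundary is needed in Theorem \ref{TwoBalls}, and our proof does not apply to wild balls whose interiors fail to cover.

\begin{question}
Which compact contractible 4-manifolds with Haken boundary are unions of two balls?
\end{question}

\begin{question}
Is the Mazur manifold the union of two wildly embedded 4-balls?
\end{question}

\begin{question}
Is every compact acyclic 4-manifold with the disjoint spines property the product of a 3-manifold and an interval?
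\end{question}

\section{Appendix: The Curvature Estimate}

We prove Theorem \ref{Curvature} by replacing $A$ with a piecewise smooth connection, to which Stokes' theorem applies.

\textbf{Setup:} Let $A$ have small curvature. Put $\varphi_v=\sqrt{p_v}$, which is smooth on each closed simplex. At each point of $Y$, form the Hermitian block matrix
\[
P=(\varphi_u\varphi_vA_{uv})_{u,v}\qquad\text{on }\ \textstyle\bigoplus_v\CC^m .
\]
An entry is taken to be zero unless $u$ and $v$ are vertices of the smallest simplex containing the point.

On a simplex with first vertex $v_0$, choose a gauge in which every $A_{v_0v}$ equals $1$. Write $A_{uv}=\exp f_{uv}$. Then $f_{vu}=-f_{uv}$ and $f=O(|F|)$, and
\begin{equation}\label{LocalF}
F(uvw)=f_{uv}+f_{vw}-f_{uw}+O(|F|^2).
\end{equation}
Here, and in Lemma \ref{LocalOmega}, only the values of $F$ on the given simplex are involved.

When $f=0$, the matrix $P$ is a projection of rank $m$. In general, therefore, $P$ has $m$ eigenvalues near $1$ and the rest near $0$. Let $\Pi$ be the spectral projection for the first group. Its image is a piecewise smooth vector bundle over $Y$. The connection $\Pi\circ d$ on this bundle has curvature $\Omega=\Pi\,d\Pi\wedge d\Pi\,\Pi$. The 4-form $\theta=-\tr(\Omega\wedge\Omega)$ is closed and gauge invariant. Over a subcomplex, the whole construction depends only on the restriction of $A$ to that subcomplex.

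\begin{lemma}\label{LocalOmega}
On each simplex, in a suitable unitary frame, $\Omega=\omega(F)+O(|F|^2)$.
\end{lemma}

\begin{proof}
Use the gauge above, and put $\beta_u=\sum_vp_vf_{uv}$. These matrices are skew-Hermitian, and $\sum_up_u\beta_u=0$. First-order perturbation of the eigenspace gives a unitary frame $e$ for the image of $\Pi$ with blocks
\[
e_u=\varphi_u(1+\beta_u)+O(|f|^2).
\]
The frame is smooth in $f$ and in the point of the simplex, so the error estimate also holds for derivatives along the simplex. Since $\sum_u\varphi_u\,d\varphi_u=0$, the connection form is
\[
e^*de=\sum_{u<v}f_{uv}\,(p_u\,dp_v-p_v\,dp_u)+O(|f|^2).
\]
The sum is the Whitney form of the 1-cochain $f$. Its exterior derivative is the Whitney form of the coboundary of $f$. The lemma follows from \eqref{LocalF}.
\end{proof}

\begin{proof}[\textnormal{\textsc{Proof of Theorem \ref{Curvature}}}]
The first estimate holds because $x$ is a cocycle. The second follows by applying \eqref{LocalF} on each 3-simplex.

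For the third, Lemma \ref{LocalOmega} gives
\[
\int_\zeta\theta=Q_A(F,F)+O(|F|^3).
\]
So it suffices to show that $\int_\zeta\theta=O(|x|^3)$. Join $A$ to $\cR$ by two paths. Along the first, replace $x$ by $tx$ as $t$ runs from $1$ to $0$, leaving the edges outside $N$ unchanged. Along the second, move the edges outside $N$ on a shortest path to $\cR$. All of these connections have small curvature. At the endpoint, $\Omega=0$ by Lemma \ref{LocalOmega}.

Along either path, the construction gives a closed form $\theta$ on $Y\times[0,1]$. By Stokes' theorem, the change in $\int_\zeta\theta$ is, up to sign, the integral of $\theta$ over $\partial\zeta\times[0,1]$. On the second path this integral is zero, since $\theta$ is pulled back from the 3-dimensional complex $N$.

On the first path, the part of $\Omega$ tangent to $N$ is $O(|x|^2)$, by Lemma \ref{LocalOmega} and the first estimate. The part involving $dt$ is $O(|x|)$, because $\partial\Pi/\partial t=O(|x|)$. On the product of a 3-simplex with $[0,1]$, every term of $\theta$ has one factor of each kind. The integral is therefore $O(|x|^3)$.
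\end{proof}

\end{document}
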